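\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ob}{Ob}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\J}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathbb E}
\newcommand{\fr}{\mathrm{fr}}

\title{Counts of stable maps in algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

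\begin{abstract}
In \cite{AB}, Abouzaid and Bai posed the problem of constructing cobordism valued Gromov-Witten invariants within algebraic geometry. We solve this problem over any field of characteristic zero, using an algebraic form of the normally complex perturbations of Fukaya, Ono and Parker. Every quasi-projective Deligne-Mumford quotient stack with a perfect obstruction theory receives a deformation invariant virtual class in the integral algebraic cobordism of its coarse space. For Fano varieties, this class lifts the usual genus zero virtual class whenever there are at least two marked points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Stable maps have automorphisms, so the Gromov-Witten classes of a smooth projective variety \cite{LT,BF,Beh} are algebraic cycles with rational coefficients. The suggestion that there should be finer invariants with values in cobordism goes back to Kontsevich \cite{Kon}. Abouzaid and Bai \cite{AB} constructed such invariants for symplectic manifolds, by a general position argument for smooth sections. In the introduction to \cite{AB}, they state as an open problem the construction of complex or algebraic cobordism valued invariants by algebraic geometry, building on \cite{LT,BF}.

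We solve this problem using the idea proposed by Fukaya and Ono \cite{FO} and worked out by Parker \cite{Par}: perturb the equations of the moduli space by equivariant polynomials, and keep only the closure of the automorphism free solutions.

\medskip

Fix a field $k$ of characteristic $0$. Let $\Omega_*$ be the algebraic cobordism of Levine and Morel \cite{LM}. Fix also a resolution of singularities $R(Y)\to Y$ which is functorial for regular morphisms, as provided by \cite{Tem}. Call a vector bundle on a stack \emph{faithful} if every automorphism group acts faithfully on the corresponding fiber.

\begin{thm}\label{main}
Let $B$ be a smooth affine variety. Let $\M$ be a separated Deligne-Mumford stack of finite type over $B$, with a faithful vector bundle and a quasi-projective coarse space $\pi:\M\to M$. To each perfect obstruction theory $\EE$ of rank $d$ on $\M$ relative to $B$ there is associated a class
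\[[\M]^{\Omega}\in\Omega_{d+\dim B}(M)\]
with the following properties.
\begin{enumerate}
\item\label{m1} If $g:B'\to B$ is a morphism of smooth affine varieties, then
\[g^![\M]^\Omega=[\M\times_BB']^\Omega.\]
\item\label{m2} The class is compatible with restriction to open substacks. If $\M$ is a scheme, it is the usual virtual class in algebraic cobordism.
\item\label{m3} Let $\Ob=h^1(\EE^\vee)$, and let $M^\fr\subset M$ be the closure of the automorphism free locus. If $\pi_*\Ob=0$, and in particular if $\M$ is unobstructed, then
\[[\M]^\Omega=[R(M^\fr)\to M].\]
\item\label{m4} Suppose that for every geometric point $x$ and every nontrivial subgroup $\Gamma\leq\Aut(x)$, the $\Gamma$-invariant part of $\EE_x^\vee$ has virtual dimension less than $d$. Then the image of $[\M]^\Omega$ in $\CH_*(M)\otimes\mathbb Q$ is the pushforward of the Behrend-Fantechi class.
\end{enumerate}
\end{thm}

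No denominators are allowed in $\Omega_*(M)$. The image of $[\M]^\Omega$ in the integral Chow group $\CH_*(M)$ does not depend on $R$.

Applied to stable maps into a smooth projective variety $X$, the theorem gives deformation invariant classes
\[GW^\Omega_{g,m,\beta}(X)\in\Omega_*(\overline M_{g,m}\times X^m)\]
for every genus and curve class. Over $\mathbb C$, these map to classes in complex cobordism.

In section \ref{curves} we also verify the hypothesis of item \ref{m4} when $X$ is Fano, $g=0$ and $m\geq2$. The ordinary Gromov-Witten classes are then represented by algebraic cycles with integer coefficients. As a consequence, every genus zero invariant of a Fano variety with two point insertions and algebraic remaining insertions is a multiple of the torsion order of the variety.

\subsection{Outline of the construction of polynomial perturbations}

\

Suppose that $\M$ is the zero locus of a section $s$ of a vector bundle $E$ over a smooth stack $\U$. Locally, $s$ is a $\Gamma$-equivariant map $V\to W$ between representations of a finite group. In \cite{Par}, $s$ is replaced by a section which is a sum of invariant smooth functions times equivariant polynomials. The new section is required to be transverse to a Whitney stratification of the universal zero locus
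\[\{(p,x)\text{ so that }p(x)=0\}\subset\mathrm{Poly}^\Gamma(V,W)\times V.\]
Three features of this procedure need an algebraic replacement.

The first is the use of cutoff functions. A bundle on a projective stack may have no sections at all. We pull $\M$ back to an affine bundle over $M$ whose total space is affine. This does not change $\Omega_*$. Afterwards there is a global chart $(\U,E,s)$, and finitely many global sections of $E$ generate all equivariant polynomials at every point.

The second is the choice of one small generic perturbation. We use instead a whole vector space $P$ of sections, and consider
\[\Z=\{s+p=0\}\subset\U\times P.\]
We take the closure of the automorphism free part of $\Z$ in the coarse space and resolve it. The Gysin map for $0\in P$ then returns a class on the original moduli space.

The third is the notion of transversality. Ours is that the obstruction sheaf has no invariant sections:
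\[\pi_*\Ob=0.\]
This does not make $\Z$ smooth. It does make any family of such stacks formally trivial, so that resolution commutes with passing to a fiber. Independence of $P$ and deformation invariance both come from this one fact.

\subsection{Example: how a point with an automorphism is counted}

\

Let $\mu_2$ act on $\mathbb A^1$ by the sign character, let $E$ be the corresponding line bundle on $[\mathbb A^1/\mu_2]$, and let $s=x^{2r+1}$. The zero stack has a single point, which has an automorphism, and its Behrend-Fantechi class has degree $r+\frac12$. The invariant sections of $E$ are generated by $x$, so we consider $x^{2r+1}+px=0$. In the coordinate $y=x^2$ on the coarse space, the closure of the automorphism free solutions is the smooth curve $y^r+p=0$. Intersecting with $p=0$ gives
\[[\M]^\Omega=r[\mathrm{pt}].\]

The class may also be nonzero when the rational class vanishes. Take $\M=[\mathbb A^2/\mu_2]$, the sign line bundle, and $s=0$. The perturbed equation is $ax+by=0$. For $(a,b)\neq0$, this cuts out a ruling of the quadric cone $M$. The image of $[\M]^\Omega$ in $\CH_1(M)=\mathbb Z/2$ is therefore the generator.

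\subsection{Comparison to earlier virtual classes}

\

Bai and Xu \cite{BX} developed the perturbations of \cite{FO,Par} into integral homology classes for symplectic manifolds, and asked for an algebro-geometric interpretation of them. The idea of applying a functorial resolution to the perturbed zero locus is due to Abouzaid and Bai \cite{AB}. Both constructions use smooth perturbations, and neither shows that the resulting classes are algebraic. We do not prove that our classes agree with theirs; see section \ref{future}. Transversality to a universal zero locus appears earlier, for real representations, in the work of Bierstone \cite{Bie} and Field \cite{Fie}.

In algebraic geometry, virtual classes in algebraic cobordism were constructed for schemes by Lowrey and Sch\"urg \cite{LS} and by Kiem and Park \cite{KP}. Levine \cite{Lev} constructed motivic virtual classes, and also used affine bundles to simplify obstruction theories. There are versions for stacks, for example \cite{Khan}, but pushing these forward to the coarse space or to a point requires rational coefficients. The quantum cobordism of Coates and Givental \cite{CG} is rational as well. Lee's quantum $K$-theory \cite{Lee} is both algebraic and integral, but it does not provide a cobordism class.

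For Fano manifolds, the integrality of the genus zero numbers with at least three insertions is due to Ruan and Tian \cite{RT}, and Chou \cite{Chou} has proved integrality results for such numbers algebraically, using quantum $K$-theory. An integral homology class with an algebraic multiple need not be algebraic, so these results do not give integral cycles.

\section{Affine Kuranishi charts}

From now on, a \emph{stack} is a separated Deligne-Mumford stack of finite type over $k$ which admits a faithful vector bundle. The coarse space of $\X$ is written $\pi:\X\to X$, and similarly for other letters. We use the following facts from \cite[section 2]{AV}. The functor $\pi_*$ is exact. It commutes with base change on $X$, as does the formation of the coarse space. \'Etale locally on $X$, the stack is the quotient of a scheme by a finite group.

Call $\X$ \emph{coarsely affine} if $X$ is affine. Then $H^0$ is exact on quasi-coherent sheaves, with three consequences.
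\begin{itemize}
\item Vector bundles are projective objects. In particular, maps of vector bundles extend from closed substacks, and a morphism in the derived category from a bounded complex of vector bundles is a homotopy class of chain maps.
\item The frame bundle of a faithful vector bundle is an affine scheme, by Serre's criterion. So $\X=[\Spec A/GL_N]$, and every coherent sheaf is a quotient of a vector bundle.
\item Every neighborhood of a closed substack contains a coarsely affine neighborhood of the form $\{f\neq0\}$. We refer to passing to such a neighborhood as \emph{shrinking}.
\end{itemize}

In this section, $\X$ is a coarsely affine stack over a smooth affine variety $B$.

\begin{defn}
An embedding of $\X$ is a closed immersion over $B$ into a coarsely affine stack $\U$ which is smooth over $B$. A refinement of $\X\subset\U$ is an embedding $\X\subset\U'$ with a smooth affine morphism $q:\U'\to\U$ which is compatible with the maps from $\X$ and to $B$.
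\end{defn}

\begin{lemma}\label{embed}
An embedding of $\X$ exists. Given an embedding, any vector bundle on $\X$ extends to some refinement. Any two embeddings have a common refinement.
\end{lemma}

\pf Write $\X=[\Spec A/GL_N]$, and embed $\Spec A$ equivariantly as a closed subscheme of a representation $V$. All orbits in $\Spec A$ have finite stabilizer, so they are closed, and $\Spec A$ consists of stable points. Choose an invariant function $f$ which is $1$ on $\Spec A$ and $0$ on the closed set of points which are not stable. The action on $V_f$ is proper with affine quotient \cite{GIT}, so we may take $\U=[V_f/GL_N]\times B$.

A vector bundle $F$ on $\X\subset\U$ is a quotient, and hence a summand, of the restriction of a vector bundle $W$ on $\U$. Let $\U'\to\U$ be the bundle of idempotents in $\End W$. This morphism is smooth and affine. The projector onto $F$ lifts the embedding to $\U'$, and the image of the universal idempotent extends $F$.

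Finally, let $\U_1$ and $\U_2$ be two embeddings. Choose a faithful bundle of rank $N$ on $\U_2$, and extend its restriction to $\X$ over a refinement $\U_1'$ of $\U_1$. Faithfulness is an open condition, so after shrinking the extension is faithful. Both $\U_1'$ and $\U_2$ are then smooth and affine over $BGL_N\times B$. Their fiber product over $BGL_N\times B$ is a common refinement. \stop

Let $\X\subset\U$ be an embedding with ideal $I$. The truncated cotangent complex of $\X$ over $B$ is
\[L=[I/I^2\longrightarrow\Omega_{\U/B}|_\X].\]
Recall from \cite{BF} that a perfect obstruction theory is a morphism $\EE\to L$ from a perfect complex of amplitude $[-1,0]$ which is bijective on $h^0$ and surjective on $h^{-1}$. Fix one.

\begin{defn}
A presentation of $\EE$ is a surjection $F\to I/I^2$ from a vector bundle so that $[F\to\Omega_{\U/B}|_\X]$ is isomorphic to $\EE$ over $L$.

A chart $(\U,E,s)$ is an embedding, with a section $s$ of a vector bundle $E$ on $\U$, so that $\X$ is the zero stack of $s$ and $s:E^\vee|_\X\to I/I^2$ is a presentation.
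\end{defn}

\begin{lemma}\label{presentation}
For each embedding, a presentation exists and is unique up to isomorphism over $I/I^2$.
\end{lemma}

\pf Abbreviate $\Omega_{\U/B}|_\X$ to $\Omega$. Represent $\EE\to L$ by a chain map from a two term complex of vector bundles. Add an acyclic complex $[K\xrightarrow{\mathrm{id}}K]$, where $K$ is a vector bundle surjecting onto $I/I^2$. The chain map is now surjective in both degrees. Its kernel $N$ has $h^0(N)=0$, and $N^0$ is a vector bundle, so $N^{-1}\to N^0$ has a section. Dividing by the resulting acyclic subcomplex leaves a presentation.

Given two presentations, there is a quasi-isomorphism $\phi:[F\to\Omega]\to[F'\to\Omega]$ which commutes with the maps to $L$ up to a homotopy $\Omega\to I/I^2$. Lift this homotopy to $F'$, and use it to modify $\phi$ so that $\phi$ commutes strictly with the maps to $L$. Then $\phi$ is the identity on $\Omega$, so it is an isomorphism $F\to F'$. \stop

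Suppose that $q:\U'\to\U$ is a refinement, and that $I'$ is the ideal of $\X$ in $\U'$. Choose a splitting of the exact sequence
\begin{equation}\label{conormal}
0\longrightarrow I/I^2\longrightarrow I'/I'^2\longrightarrow\Omega_q|_\X\longrightarrow0.
\end{equation}
If $F$ is a presentation for $\U$, then $F\oplus\Omega_q|_\X$ is a presentation for $\U'$. Indeed, the old complex is a subcomplex of the new one, with acyclic quotient.

\begin{lemma}\label{charts}
\begin{enumerate}
\item A chart exists.
\item\label{lift} Let $(\U,E,s)$ be a chart and $q:\U'\to\U$ a refinement. After shrinking $\U'$, there is a chart
\[(\U',\ q^*E\oplus T_q,\ (q^*s,\sigma))\]
so that the derivative of $\sigma$ along the fibers of $q$ is the identity on $\X$.
\item\label{same} Two charts with the same embedding are isomorphic after shrinking.
\end{enumerate}
\end{lemma}

\pf Choose an embedding with a presentation $F$, and a refinement over which $F$ extends. Then $F\oplus\Omega_q|_\X$ extends to a bundle $E^\vee$. Lift $E^\vee\to I'/I'^2$ to a map $s:E^\vee\to I'$. By Nakayama's lemma, $s$ is surjective after shrinking, so it defines a chart. For the second item, argue in the same way with a lift $\sigma:\Omega_q\to I'$ of the splitting of (\ref{conormal}).

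For the third item, extend the isomorphism of Lemma \ref{presentation} over $\U$ and shrink. We may then assume that the bundles are equal and that $s'-s$ maps $E^\vee$ into $I^2$. As $s:IE^\vee\to I^2$ is surjective, there is a map $A:E^\vee\to IE^\vee$ with $s'=s\circ(1+A)$. The endomorphism $1+A$ is invertible near $\X$. \stop

\section{Transverse families}

We use resolution of singularities in the following form \cite{Tem}. Each reduced quasi-excellent noetherian $\mathbb Q$-scheme $Y$ has a projective morphism $R(Y)\to Y$ from a regular scheme, which is a sequence of blowups with centers over the singular locus, so that
\[R(Y')=R(Y)\times_YY'\]
for every regular morphism $Y'\to Y$. Smooth morphisms are regular. So are algebraic extensions of the ground field, completions of excellent local rings, and the maps $\Spec C[[t_1,\dotsc,t_r]]\to\Spec C$ for $C$ a complete local ring.

For a stack $\Z$, let $Z^\circ\subset Z$ be the open set of points without automorphisms. Over $Z^\circ$, the map $\pi$ is an isomorphism. Let $Z^\fr$ be the closure of $Z^\circ$ with its reduced structure, and define
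\[R(\Z):=R(Z^\fr).\]
The reduced closure of an open set commutes with regular base change, and hence so does $R(\Z)$.

Now let $\U$ be a coarsely affine stack which is smooth over $B$, and let $\Z$ be the zero stack of a section $s$ of a vector bundle $E$. Its obstruction sheaf relative to $B$ is
\[\Ob=\mathrm{coker}\,\big(ds:T_{\U/B}|_\Z\longrightarrow E|_\Z\big).\]

\begin{defn}
Say that $\Z$ is transverse over $B$ if $\pi_*\Ob=0$.
\end{defn}

This condition is open on $Z$, and is preserved by base change on $B$. It implies that $\Ob$ vanishes over $Z^\circ$, so $Z^\circ$ is smooth over $B$ of the expected dimension.

\begin{lemma}\label{formal}
Suppose that $k$ is algebraically closed and that $\Z$ is transverse over $B$. Let $z$ be a closed point with automorphism group $\Gamma$, and let $A$ be the complete local ring of $\Z$ at $z$, with its $\Gamma$ action. Let $t=(t_1,\dotsc,t_r)$ be local coordinates centered at the image of $z$ in $B$. Then there is a $\Gamma$-equivariant isomorphism of $k[[t]]$-algebras
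\[A\cong A_0[[t]],\qquad A_0:=A/(t).\]
\end{lemma}

\pf Replace $B$ by an affine open set on which the vector fields $\partial/\partial t_i$ are defined. Because $H^0$ is exact, these lift to vector fields $\xi_i$ on $\U$. Transversality, and exactness again, give vector fields $\eta_i$ on $\U$ which are vertical over $B$ and satisfy $ds(\eta_i)=ds(\xi_i)$ along $\Z$. Then $D_i=\xi_i-\eta_i$ preserves the ideal of $\Z$. It therefore induces a $\Gamma$-invariant derivation of $A$, with $D_it_j=\delta_{ij}$.

We now apply a lemma of Zariski \cite{Zar}. The formula
\[a\longmapsto\sum_{j\geq0}\frac{(-t_1)^j}{j!}D_1^ja\]
defines a ring homomorphism from $A$ onto $\ker D_1$ with kernel $(t_1)$, and $A=(\ker D_1)[[t_1]]$. This decomposition is $\Gamma$-equivariant, and $\ker D_1$ contains $t_2,\dotsc,t_r$. The derivations $D_2,\dotsc,D_r$ kill $t_1$, so they descend to $A/(t_1)$. The lemma follows by induction on $r$. \stop

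\begin{prop}\label{key}
Suppose that $\Z$ is transverse over $B$. Then $R(\Z)$ is smooth over $B$. For every morphism $B'\to B$ of smooth affine varieties, there is an isomorphism over $Z\times_BB'$
\[R(\Z\times_BB')\cong R(\Z)\times_BB'.\]
\end{prop}

\pf Put $\Z'=\Z\times_BB'$. We shall show that $Z'^\fr=Z^\fr\times_BB'$, and that the identity map of $Z'^\circ$ extends to the required isomorphism. These assertions, and smoothness, may be checked over the algebraic closure, so assume that $k$ is algebraically closed.

Use the notation of Lemma \ref{formal}. The complete local ring of $Z$ at $z$ is $A^\Gamma=A_0^\Gamma[[t]]$. The isomorphism $A\cong A_0[[t]]$ is equivariant, so the fixed locus of each $\gamma\in\Gamma$ in $\Spec A$ is the inverse image of its fixed locus in $\Spec A_0$. Let $\Spec C$ be the reduced closure of the automorphism free locus in $\Spec A_0^\Gamma$. It follows that the completion of $Z^\fr$ at $z$ is $\Spec C[[t]]$. Functoriality for the regular morphisms from $\Spec C[[t]]$ to $Z^\fr$ and to $\Spec C$ gives
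\begin{equation}\label{product}
R(\Z)\times_{Z^\fr}\Spec C[[t]]=R(\Spec C)\times_{\Spec C}\Spec C[[t]].
\end{equation}
On the right hand side, $t$ is a regular sequence which cuts out the regular scheme $R(\Spec C)$. So $R(\Z)\to B$ is smooth at all points over $z$.

Let $z'$ be a closed point of $\Z'$ over $z$, and let $t'$ be local coordinates at its image in $B'$. The complete local ring of $\Z'$ at $z'$ is $A_0[[t']]$, and the map $A_0[[t]]\to A_0[[t']]$ is $A_0$-linear. So $Z'^\fr$ and $Z^\fr\times_BB'$ both have completion $\Spec C[[t']]$ at $z'$, and they are equal. By (\ref{product}), both $R(\Z')$ and $R(\Z)\times_BB'$ pull back over this completion to
\[R(\Spec C)\times_{\Spec C}\Spec C[[t']].\]

Consider the scheme theoretic closure of the diagonal copy of $Z'^\circ$ in the product over $Z'^\fr$ of $R(\Z')$ and $R(\Z)\times_BB'$. This closure commutes with flat base change, and over each completion it is the graph of an isomorphism. It is therefore the graph of an isomorphism. \stop

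\section{Polynomial perturbations}

We need the following properties of $\Omega_*$ on quasi-projective schemes \cite{LM}. There are projective pushforwards, smooth pullbacks, and refined Gysin maps $g^!$ for local complete intersection morphisms. These operations are functorial and commute with each other. If $Y$ is smooth and $Y\to B$ is transverse to $g:B'\to B$, then $g^![Y]=[Y\times_BB']$. Pullback to a torsor under a vector bundle is an isomorphism. There is a map $\Omega_*\to\CH_*$ which respects all these operations.

\subsection{The class of a coarsely affine stack}

\

Let $\X$ be a coarsely affine stack over $B$, with a perfect obstruction theory of rank $d$ and a chart $(\U,E,s)$.

\begin{defn}
A perturbation is a finite dimensional vector space $P$ with a linear map $P\to H^0(\U,E)$ whose image generates $H^0(\X,\Ob)$ as an $\OO(X)$-module. Let $\Z_P\subset\U\times P$ be the zero stack of the section $(u,p)\mapsto s(u)+p(u)$.
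\end{defn}

Perturbations exist, because $\pi_*\Ob$ is coherent and $H^0(\U,E)$ surjects onto $H^0(\X,\Ob)$.

The fiber of $\Z_P$ over $0\in P$ is $\X$, so the fiber of $Z_P$ is $X$. The obstruction sheaf of $\Z_P$ relative to $B$ restricts on $\X$ to the cokernel of $P\otimes\OO_\X\to\Ob$, which is killed by $\pi_*$. By Nakayama's lemma, $\Z_P$ is transverse over $B$ after shrinking $\U\times P$ around $\X$. We always shrink in this way. Then $R(\Z_P)$ is smooth, of pure dimension $d+\dim B+\dim P$, and projective over $Z_P$.

\begin{defn}\label{class}
Using the Gysin map of $\{0\}\subset P$, define
\[[\X]^\Omega:=0^![R(\Z_P)\to Z_P]\in\Omega_{d+\dim B}(X).\]
\end{defn}

Further shrinking does not change this class. Its image in $\CH_*(X)$ is $0^![Z_P^\fr]$.

\begin{prop}\label{independent}
The class $[\X]^\Omega$ does not depend on the perturbation or the chart.
\end{prop}

\pf Let $P_1$ and $P_2$ be perturbations in the same chart, and put $P=P_1\oplus P_2$. Because $P_1$ is a perturbation, the argument above shows that $\Z_P$ is transverse over $B\times P_2$ after shrinking. By Proposition \ref{key}, $R(\Z_P)$ is smooth over $P_2$, and its fiber over $0$ is $R(\Z_{P_1})$. Factorizing $\{0\}\subset P$ through $P_1$ shows that $P$ and $P_1$ give the same class. By symmetry, so do $P$ and $P_2$.

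Any two embeddings have a common refinement. By Lemma \ref{charts}, it therefore suffices to compare a chart $(\U,E,s)$ with the chart $(\U',q^*E\oplus T_q,(q^*s,\sigma))$ of item \ref{lift} of that lemma.

Let $\V\subset\U'$ be the zero stack of $\sigma$. After shrinking, $\V\to\U$ is \'etale and representable, and the inverse image of $\X$ is $\X$. This map is bijective on automorphism groups at points of $\X$. As the inertia stacks are finite, the same holds everywhere after shrinking again. An \'etale map which preserves automorphism groups is the pullback of an \'etale map of coarse spaces \cite{Rydh}, so $\V=\U\times_UV$ with $V\to U$ \'etale.

Given a perturbation $P$ in the first chart, the sections $(q^*p,0)$ form a perturbation in the second, with zero stack $\Z_P\times_UV$. The resolution of this zero stack is $R(\Z_P)\times_UV$. The \'etale map $Z_P\times_UV\to Z_P$ is the identity over $0\in P$, so the two classes agree. \stop

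\begin{lemma}\label{basechange}
For $g:B'\to B$ a morphism of smooth affine varieties,
\[g^![\X]^\Omega=[\X\times_BB']^\Omega.\]
\end{lemma}

\pf A chart and a perturbation for $\X$ pull back to a chart and a perturbation for $\X\times_BB'$. Proposition \ref{key} gives $g^![R(\Z_P)]=[R(\Z_P\times_BB')]$, and $g^!$ commutes with $0^!$. \stop

Suppose that $\M$ is any stack with a perfect obstruction theory $\EE$, and that $a:\mathcal Y\to\M$ is a smooth representable morphism with $\mathcal Y$ coarsely affine. A splitting of $\Omega_{\mathcal Y/B}\to\Omega_a$ makes
\[a^*\EE\oplus\Omega_a\]
a perfect obstruction theory on $\mathcal Y$. Two splittings differ by a map from $\Omega_a$ to $a^*\Omega_{\M/B}=h^0(a^*\EE)$. Such a map lifts to $a^*\EE$, so the two obstruction theories are isomorphic. We call this the induced obstruction theory. Its formation is compatible with composition.

\begin{lemma}\label{smooth}
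Let $a:X'\to X$ be a smooth morphism of affine schemes, of constant relative dimension. With the induced obstruction theory,
\[[\X\times_XX']^\Omega=a^*[\X]^\Omega.\]
\end{lemma}

\pf Choose a chart $(\U,E,s)$. Smooth algebras lift along surjections of rings \cite{Ara}, so $a$ is the restriction to $X\subset U$ of a smooth morphism of affine schemes $U'\to U$. Pulling back by this morphism gives a chart for $\X\times_XX'$, and takes a perturbation to a perturbation. Both $R$ and $0^!$ commute with this pullback. \stop

\begin{lemma}\label{compare}
\begin{enumerate}
\item If $\X$ is a scheme, $[\X]^\Omega$ is the localized Euler class of $(E,s)$ for any chart.
\item Under the hypothesis of Theorem \ref{main}, item \ref{m4}, the image of $[\X]^\Omega$ in $\CH_*(X)\otimes\mathbb Q$ is the pushforward of the Behrend-Fantechi class.
\end{enumerate}
\end{lemma}

\pf If $\X$ is a scheme, then so is $\U$ after shrinking. The section $s+p$ is transverse to zero, so $R(\Z_P)=Z_P$, and its class is the localized Euler class of $s+p$. The Gysin map of the zero section of $E$ commutes with $0^!$, which proves the first item.

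In rational Chow groups, the same commutation gives
\[[\X]^{\mathrm{vir}}=0^![\Z_P]^{\mathrm{vir}}.\]
For the second item, it therefore suffices to show that $\pi_*[\Z_P]^{\mathrm{vir}}=[Z_P^\fr]$. Put $n=d+\dim B+\dim P$. For a geometric point $z$ of $\Z_P$ and a subgroup $\Gamma\leq\Aut(z)$, define
\[e(z,\Gamma):=\dim T_z(\U\times P)^\Gamma-\dim E_z^\Gamma.\]
By hypothesis, $e(z,\Gamma)<n$ if $z$ is in $\X$ and $\Gamma$ is nontrivial. In a local presentation as a quotient by a finite group, $e(\cdot,\Gamma)$ is locally constant on the fixed locus of $\Gamma$. After shrinking, the inequality therefore holds throughout $\Z_P$.

Now let $z$ be a closed point, and suppose that $\Gamma=\Aut(z)$ is nontrivial. As $\pi_*$ is exact, transversality implies that the fiber of the obstruction sheaf at $z$ has no $\Gamma$-invariant vectors. So on the $\Gamma$-fixed locus of a local presentation of $\U\times P$, the section $s+p$ of $E^\Gamma$ is transverse to zero at $z$. The locus in $\Z_P$ with automorphism group $\Gamma$ thus has dimension $e(z,\Gamma)<n$ at $z$.

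Every component of $\Z_P$ has dimension at least $n$. So every component meets $Z_P^\circ$, which is smooth of dimension $n$. It follows that $[\Z_P]^{\mathrm{vir}}$ is the sum of the components, each with multiplicity $1$, and that it pushes forward to $[Z_P^\fr]$. \stop

\subsection{Quasi-projective coarse spaces}

\

We can now prove Theorem \ref{main}. By Jouanolou's lemma \cite{Jou}, there is a torsor $a:J\to M$ under a vector bundle so that $J$ is affine. The stack $\J=\M\times_MJ$ has coarse space $J$, and carries the induced obstruction theory. As $a^*$ is an isomorphism, we may define $[\M]^\Omega$ by
\begin{equation}\label{global}
a^*[\M]^\Omega=[\J]^\Omega.
\end{equation}

Let $M'\subset M$ be open, and let $J'\to M'$ be any such torsor over $M'$. Then
\[J''=J\times_MJ'\]
is affine, smooth over $J$, and a torsor over $J'$. By Lemma \ref{smooth}, the classes defined using $J$ and $J'$ both pull back to $[\M\times_MJ'']^\Omega$. Pullback from $M'$ to $J''$ is an isomorphism, so these classes agree on $M'$. The case $M'=M$ shows that (\ref{global}) is independent of $J$. The general case gives compatibility with open restriction.

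Item \ref{m1} follows from Lemma \ref{basechange}, because $J\times_BB'$ is again affine.

The usual virtual classes, in Chow groups \cite{BF} and in algebraic cobordism \cite{LS,KP}, commute with smooth pullback and are given in a chart by the localized Euler class. Moreover, the hypothesis of item \ref{m4} passes from $\M$ to $\J$, since both sides of the inequality increase by the fiber dimension of $a$. So Lemma \ref{compare} gives item \ref{m4} and the rest of item \ref{m2}.

Finally, if $\pi_*\Ob=0$, then $P=0$ is a perturbation for $\J$, and $R(\J)=R(M^\fr)\times_MJ$. This proves item \ref{m3}. \stop

\section{Defining cobordism valued curve counts in projective varieties}\label{curves}

Let $X$ now be a smooth projective variety over $k$, and let
\[\M=\overline{\M}_{g,m}(X,\beta)\]
be the stack of stable maps. It is a proper Deligne-Mumford stack with projective coarse space \cite{FP,AV}. It has a faithful vector bundle, namely the pushforward from the universal curve of a high power of $\omega_C(\sum p_i)\otimes f^*\OO_X(3)$. It also has a standard perfect obstruction theory \cite{LT,Beh}, of rank
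\[d=(\dim X-3)(1-g)+c_1(X)\cdot\beta+m.\]
The same is true, relative to $B$ and compatibly with base change, for a smooth projective family over $B$.

\begin{defn}
Define
\[GW^\Omega_{g,m,\beta}(X)\in\Omega_d(\overline M_{g,m}\times X^m)\]
to be the pushforward of $[\M]^\Omega$ by the stabilization and evaluation maps. The factor $\overline M_{g,m}$ is the coarse space, and is omitted if $2g-2+m\leq0$.
\end{defn}

Theorem \ref{main} gives the following.

\begin{thm}
The classes $GW^\Omega_{g,m,\beta}$ are deformation invariant: for a smooth projective family over a smooth affine variety $B$, the classes of the fibers over $B(k)$ are the Gysin restrictions of a single class of the family. If all stable maps in $\M$ are unobstructed and automorphism free, then
\[GW^\Omega_{g,m,\beta}(X)=[\M\to\overline M_{g,m}\times X^m].\]
\end{thm}

When $k=\mathbb C$, applying the natural map $\Omega_*\to MU_{2*}$ for projective varieties gives invariants in complex cobordism.

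In general, the image of $GW^\Omega$ in rational Chow groups may differ from the ordinary class, because curves with automorphisms have been discarded. In the following case there is no difference.

\begin{thm}\label{fano}
Suppose that $X$ is Fano, $g=0$ and $m\geq2$. Then the pushforward to $M$ of the Behrend-Fantechi class is the image of $[\M]^\Omega$. In particular, the ordinary Gromov-Witten class in $\CH_*(\overline M_{0,m}\times X^m)\otimes\mathbb Q$ is represented by a cycle with integer coefficients.
\end{thm}

\pf We verify the hypothesis of Theorem \ref{main}, item \ref{m4}. Let $\Gamma$ be a nontrivial group of automorphisms of a stable map $f:(C,p_1,\dotsc,p_m)\to X$. The virtual tangent space at $f$ is the sum of $\chi(C,f^*TX)$ and the virtual space $T$ of deformations minus infinitesimal automorphisms of the pointed curve.

The map $f$ factors through a map $\bar f:C/\Gamma\to X$, and the invariant part of $\chi(C,f^*TX)$ has dimension
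\[\chi(C/\Gamma,\bar f^*TX)=\dim X+c_1(X)\cdot\bar f_*[C/\Gamma].\]
Stable pointed curves of genus $0$ have no automorphisms, so $\Gamma$ does not fix every noncontracted component pointwise. As $X$ is Fano, the dimension above is at most $\dim X+c_1(X)\cdot\beta-1$. It remains to prove that $\dim T^\Gamma\leq m-3$.

Regard $C$ as a tree rooted at $p_1$. The stabilizer of a component fixes the special point leading to the root. It therefore acts on the component through a cyclic group of rotations, which has exactly one other fixed point if it is nontrivial. Call a component \emph{terminal} if this rotation group is nontrivial and its second fixed point is neither a node nor a marked point. Call a node \emph{balanced} if its stabilizer acts trivially on its smoothing parameter. Let $e$, $u$ and $b$ be the numbers of orbits of nodes, unbalanced nodes and terminal components respectively.

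There are $e+1$ orbits of components. Each contributes to $\dim T^\Gamma$ the number of special or branch points on its quotient, minus $3$. Each orbit of balanced nodes contributes $1$. Therefore
\[\dim T^\Gamma=(m+2e+b)-3(e+1)+(e-u)=m-3+b-u.\]

To see that $b\leq u$, start at a terminal component, choose $\gamma\in\Gamma$ which rotates it nontrivially, and walk towards the root. Whenever we cross a balanced node, $\gamma$ also rotates the next component nontrivially, and that node is the second fixed point of this component. Suppose that we reach $p_1$ crossing only balanced nodes. Then the only fixed points of $\gamma$ on $C$ are $p_1$, the nodes crossed, and the unmarked fixed point on the terminal component. This is impossible, because $\gamma$ fixes $p_2$. So we meet a first unbalanced node. The terminal component is recovered from this node by following second fixed points away from the root. This gives an equivariant injection from terminal components to unbalanced nodes, so $b\leq u$. \stop

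The next statement needs the classes to be both integral and algebraic. Suppose that $k$ is algebraically closed, let $K=k(X)$, let $\eta\in X(K)$ be the generic point, and let $x\in X(k)$. The \emph{torsion order} of $X$ is the order of $\eta-x$ in $\CH_0(X_K)$. It is the least positive multiple of the diagonal which admits a decomposition, if there is one; see \cite{CL}.

\begin{cor}
Let $X$ be a Fano variety over an algebraically closed field of characteristic $0$. For $m\geq2$ and $\gamma_3,\dotsc,\gamma_m\in\CH^*(X)$, the ordinary Gromov-Witten invariant
\[N=\langle\mathrm{pt},\mathrm{pt},\gamma_3,\dotsc,\gamma_m\rangle_{0,\beta}\]
is an integer divisible by the torsion order of $X$.
\end{cor}

\pf Take the image of $[\M]^\Omega$ in $\CH_*(M)$, intersect it with the pullbacks of the $\gamma_i$, and extend scalars to $K$. Then apply the Gysin map of the point $(\eta,x)$ of $X_K\times X_K$ along the first two evaluation maps. We may assume that the dimensions match, as otherwise $N=0$. The result is an integral zero cycle $\sum n_zz$ on $M_K$, supported where the first two marked points map to $\eta$ and $x$. By Theorem \ref{fano}, its degree is $N$.

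Let $z$ be a point of this cycle, with residue field $K'$. It corresponds to a stable map $f:C\to X$ over $\overline{K'}$ which is isomorphic to its Galois conjugates. These isomorphisms are unique up to $\Aut(f)$. So the quotient $C/\Aut(f)$, with its marked points and its map to $X$, descends to $K'$. This quotient is a tree of rational curves. Each component and node of the chain joining the first two marked points is defined over $K'$, so this is a chain of projective lines over $K'$. Hence $\eta=x$ in $\CH_0(X_{K'})$.

Pushing forward gives $[K':K](\eta-x)=0$ in $\CH_0(X_K)$. Multiplying by $n_z$ and summing gives $N(\eta-x)=0$. \stop

For any other smooth projective variety, the same proof applies with $N$ defined using $GW^\Omega$.

\section{Generalizations and open questions}\label{future}

Nothing in this section is used above or claimed as a theorem.

\subsection{Relationship with the symplectic invariants}
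We expect the homology class of $GW^\Omega$ to be the automorphism free class of \cite{Par,BX}. A proof would require a comparison of algebraic and symplectic charts which respects the complex structures normal to the strata. The cobordism classes of \cite{AB} are made with different resolution algorithms, so an equality in cobordism could only be expected after matching these choices.

\subsection{Products and gluing}
Functorial resolution is not compatible with products, so we do not claim that $[\M]^\Omega$ is multiplicative. Nor do we claim the splitting axiom. Bai and Xu \cite{BX} point out that even in homology, this axiom should only hold with a deformed Poincar\'e pairing. It would be useful to find the corresponding deformation on integral Chow groups.

\subsection{Other automorphism groups}
Lemma \ref{formal} trivializes a transverse family together with its group action. So the closure of the locus with any prescribed automorphism group and virtual normal representation should be usable in place of $Z^\fr$. This would give algebraic versions of the invariants counting curves with automorphisms in \cite{Par}.

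\subsection{Positive characteristic}
The cycle $0^![Z_P^\fr]$ needs no resolution of singularities, and it may well define an invariant of tame stacks in any characteristic. Stable maps with wild automorphisms seem to require a new idea, because $\pi_*$ is then no longer exact.

\end{document}
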